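\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.4cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\S}{\mathbb S}
\newcommand{\G}{\Gamma}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\Diff}{\mathsf{Diff}}
\newcommand{\fw}{\operatorname{FW}}
\newcommand{\rk}{\operatorname{rk}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Finite orbits, smoothability, and Zimmer's conjecture for singular actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
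We prove that an action of a group with property $\fw$ by countably singular diffeomorphisms of a closed manifold is smoothable if and only if it is smoothable near each periodic point. This removes the aperiodicity assumption from a theorem of Lodha, Matte Bon and Triestino. An example shows that one fixed point can prevent smoothing outside every countable closed invariant set. In the applications to Zimmer's program, we improve the conclusion from a finite orbit to a finite image in two settings. The first is that of volume-preserving singular actions, in the whole conjectured range of dimensions, and of area-preserving actions of Kazhdan groups on surfaces; these results are new even for $C^1$-diffeomorphisms. The second is that of piecewise $C^1$ actions, in particular PL actions, in dimension less than the rank.
\end{abstract}

\section{Introduction}

Let $M$ be a differentiable manifold and fix $r\in[1,\infty]$. A point is \emph{singular} for a homeomorphism if the latter is not a $C^r$-diffeomorphism on any neighbourhood of that point. Following \cite{LMT}, we write $\Omega\Diff^r(M)$ for the group of \emph{countably singular} diffeomorphisms, those with countably many singular points. We call an action $\G\to\Omega\Diff^r(M)$ \emph{smoothable} if some countably singular diffeomorphism $M\to N$ conjugates it into $\Diff^r(N)$.

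Recall that $\G$ has \emph{property $\fw$} if, whenever a subset $A$ of a $\G$-set satisfies $|gA\triangle A|<\infty$ for all $g$, there is an invariant subset $B$ with $|A\triangle B|<\infty$. Groups with Kazhdan's property $(T)$ have property $\fw$. Lodha, Matte Bon and Triestino \cite[Theorem 1.1]{LMT} proved that a countably singular action of a finitely generated group with property $\fw$ on a closed manifold is smoothable \emph{or has a finite orbit}. The second alternative says nothing further about the action, and it persists in their applications to Zimmer's conjecture. The aim of this paper is to resolve it.

We say that an action is \emph{locally smoothable} at a periodic point $x$ if some countably singular chart around $x$ turns the germs at $x$ of all elements of the stabiliser $\G_x$ into germs of diffeomorphisms.

\begin{thm}\label{t-local}
Let $M$ be a closed differentiable manifold and $\G$ a finitely generated group with property $\fw$. An action $\G\to\Omega\Diff^r(M)$ is smoothable if and only if it is locally smoothable at every periodic point.
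\end{thm}

This contains the theorem of \cite{LMT}, and applies for instance whenever no periodic point is singular. Theorem~\ref{t-main} is a version for arbitrary geometric structures and for compact invariant subsets of open manifolds.

When each element has \emph{finitely} many singular points, the action can always be smoothed outside a finite invariant set \cite{LMT,Cor}. One would therefore expect that, in general, it can be smoothed outside a countable closed invariant set. This is false.

\begin{thm}\label{t-example}
There is an action $\G\to\Omega\Diff^\infty(\S^8)$ of a Kazhdan group, whose only finite orbit is a fixed point, with the following property. For no countable closed invariant set $K$ is the action on $\S^8\setminus K$ smoothable, even in class $C^1$.
\end{thm}

We turn to the applications. Throughout, $G$ is a connected Lie group with finite centre, simple Lie algebra $\mathfrak g$, and real rank $\rk G\ge2$. Let $n_G$ be the least dimension of a non-trivial real representation of $\mathfrak g$. Let $d_G$ be the least positive dimension of a homogeneous space of a compact form of a simple factor of $\mathfrak g_{\mathbb C}$. We say that $(\G,d)$ is in the \emph{Zimmer range} if
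\begin{enumerate}[(a)]
\item $\G$ is a countable Kazhdan group and $d\le2$, or
\item $\G$ is a lattice in $G$ and $d<\min\{n_G,d_G\}$.
\end{enumerate}
Zimmer conjectured that in this range every volume-preserving action on a closed $d$-manifold has finite image. After the work of Brown, Fisher and Hurtado \cite{BFH,BFH2} and of An, Brown and Zhang \cite{ABZ}, this was recently proved by Lee and Miller \cite{LM} for $C^r$-actions with $r\ge10\lfloor d/4\rfloor+9$. In class $C^1$, case (b) is known for $d\le\rk G$ \cite{BDZ,BFH2}. For countably singular $C^2$-actions with $d\le \rk G$, a finite orbit is obtained in \cite{LMT}.

We also allow singularities along hypersurfaces. A homeomorphism $g$ is \emph{piecewise $C^1$} if near each point there are finitely many $C^1$-diffeomorphisms $g_1,\dots,g_m$ with $g(x)\in\{g_1(x),\dots,g_m(x)\}$ for every $x$. This includes PL and piecewise projective homeomorphisms.

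\begin{thm}\label{t-volume}
Let $(\G,d)$ be in the Zimmer range, with $d\ge2$, and let $M$ be a connected differentiable $d$-manifold, not necessarily compact. Let $\G$ act on $M$ by homeomorphisms preserving a probability measure $\mu$. Assume that every element is differentiable $\mu$-almost everywhere, and is piecewise $C^1$ outside a closed $\mu$-null set of topological dimension at most $d-2$. Then the action has finite image.
\end{thm}

The assumptions hold for countably singular $C^1$-actions when $\mu$ has no atoms, for piecewise $C^1$ actions when $\mu$ is a volume, and for $C^1$-actions with any $\mu$. For example, for lattices in $\mathsf{Sp}(2n,\R)$ the range for volume-preserving $C^1$-actions grows from $d\le n$ to $d\le 2n-1$. On the sphere, the singular set can be arbitrary.

\begin{thm}\label{t-sphere}
A countable Kazhdan group of area-preserving homeomorphisms of $\S^2$ that are differentiable almost everywhere (for instance, bi-Lipschitz) is finite.
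\end{thm}

Our last result needs no invariant measure. It answers, in dimension less than the rank, the question in \cite{LMT} on Zimmer's conjecture for piecewise differentiable and PL actions. The closest earlier result we know is due to Ye \cite{Ye}, who treated PL actions of $2$-big lattices on surfaces other than the torus and the Klein bottle.

\begin{thm}\label{t-piecewise}
Let $\G$ be a lattice in $G$, and let $M$ be a connected manifold of dimension $d<\rk G$ with a piecewise $C^1$ atlas (for instance, a differentiable or PL manifold).
\begin{enumerate}[(i)]
\item Every action of $\G$ on $M$ by piecewise $C^1$ homeomorphisms with a relatively compact orbit has finite image. In particular this holds for all such actions if $M$ is closed.
\item Suppose that $d\ge2$, that every element is piecewise $C^1$ outside a countable closed set, and that the image is infinite. Then every non-empty compact invariant set contains a periodic point at which no countably singular chart makes the stabiliser piecewise $C^1$.
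\end{enumerate}
\end{thm}

The bound on $d$ is optimal for $\mathsf{SL}(n,\R)$, as the action on $\S^{n-1}$ shows.

The paper is organised as follows. Section~\ref{s-fw} proves Theorems~\ref{t-local} and~\ref{t-example}. It uses the commensurated set and the Cantor--Bendixson rank of \cite{LMT}, phrased in terms of geometric structures as in \cite{Cor}. A second induction is needed, because repairing the action at a periodic point may create worse singularities elsewhere. Section~\ref{s-T} contains the main new tool, a measurable smoothing theorem with no condition on the size of the singular set (Theorem~\ref{t-lie}). Zimmer \cite{Z91} showed that a smooth volume-preserving action of a Kazhdan group with an invariant measurable metric has discrete spectrum. We show that the compact group arising in this way is a Lie group with orbits of dimension at most $d$. In the Zimmer range this produces finite orbits. Section~\ref{s-piecewise} passes from a finite orbit to a finite image, and Section~\ref{s-sphere} treats the sphere.

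The following problems are not settled here.

\begin{ques}
For smooth actions, \cite{LM} gives an invariant Riemannian metric whenever there is a measurable one. In class $C^1$ we only obtain a measurable model. Is such an action equicontinuous?
\end{ques}

\begin{ques}
Can the periodic points in Theorem~\ref{t-piecewise}(ii) occur? Excluding them would prove Zimmer's conjecture for arbitrary smooth actions on $\R^d$ with $d<\rk G$.
\end{ques}

\begin{ques}
Does Theorem~\ref{t-piecewise}(i) hold in the larger range predicted for groups other than $\mathsf{SL}(n,\R)$?
\end{ques}

\section{Property $\fw$ and smoothing along invariant sets}\label{s-fw}

Let $\cG$ be the groupoid of germs of a pseudogroup of homeomorphisms of $\R^d$, and let $M$ be a $\cG$-manifold. In this section a point is singular for a map if the germ there, read in charts, is not in $\cG$. The terms \emph{countably singular} and \emph{locally smoothable} are understood accordingly. Theorem~\ref{t-local} is the case $Y=M$ of the following.

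\begin{thm}\label{t-main}
Let a finitely generated group $\G$ with property $\fw$ act on $M$ by countably singular homeomorphisms, and let $Y\subset M$ be compact and invariant. The following are equivalent:
\begin{enumerate}[(i)]
\item the action is locally smoothable at every periodic point of $Y$;
\item there are a $\cG$-manifold $N$ and a countably singular homeomorphism $\varphi\colon M\to N$ such that no element of $\varphi\G\varphi^{-1}$ has a singular point in $\varphi(Y)$.
\end{enumerate}
\end{thm}

\subsection{Comparing structures}

Given two $\cG$-structures $\sigma,\tau$ on open subsets of the topological manifold $M$, let $\Delta(\sigma,\tau)$ be the set of points at which their germs differ. It is closed in their common domain. By a \emph{structure} we mean one that differs from the given structure of $M$ on a countable set. The group $\G$ acts on structures and on their germs. Condition (i) says that each periodic point $x\in Y$ carries a $\G_x$-invariant germ. For (ii) it suffices to find a global structure $\tau$ with $g\tau_x=\tau_{gx}$ for all $x\in Y$ and $g\in\G$, since we can then take $N=(M,\tau)$ and $\varphi=\mathrm{id}$.

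Write $E^{(\alpha)}$ for the $\alpha$-th Cantor--Bendixson derivative of $E$. For $x\in Y$ and an ordinal $\alpha$, we set
\[
\sigma_x\sim_\alpha\tau_x\quad\Longleftrightarrow\quad x\notin(\Delta(\sigma,\tau)\cap Y)^{(\alpha)}.
\]
Since $(E\cup F)^{(\alpha)}=E^{(\alpha)}\cup F^{(\alpha)}$ for closed sets, these are equivalence relations on germs. They are preserved by $\G$ and become coarser as $\alpha$ grows. The relation $\sim_0$ is equality, and any two germs at $x$ are related by $\sim_{\omega_1}$. At a limit ordinal, $\sim_\alpha$ is the union of the preceding relations.

For global structures, $\sigma\sim_\alpha\tau$ means that the relation holds at every point of $Y$. A global structure $\sigma$ is \emph{$\alpha$-invariant} if $g\sigma\sim_\alpha\sigma$ for all $g\in\G$; it suffices to check this on generators. A germ $\eta$ at $x$ is $\alpha$-invariant if $g\eta\sim_\alpha\eta$ for all $g\in\G_x$.

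\begin{lem}\label{l-glue}
Let $\sigma$ be a global structure, $E\subset Y$ a finite set, and $\eta_x\sim_{\alpha+1}\sigma_x$ germs at the points $x\in E$. There is a global structure $\sigma'$ with $\sigma'_x=\eta_x$ for $x\in E$, and $\sigma'_y\sim_\alpha\sigma_y$ for $y\in Y\setminus E$.
\end{lem}
\begin{proof}
Choose a representative $\eta$ of $\eta_x$. The set $(\Delta(\eta,\sigma)\cap Y)^{(\alpha)}$ does not accumulate at $x$. Take a small closed ball around $x$ that contains no point of this set other than possibly $x$, and whose boundary misses the countable set $\Delta(\eta,\sigma)$. The two structures agree near the boundary, so we may replace $\sigma$ by $\eta$ inside the ball. Do this in disjoint balls for all $x\in E$.
\end{proof}

The next lemma is the argument of \cite{LMT} for finitely many singularities.

\begin{lem}\label{l-fw}
If $\sigma$ is $(\delta+1)$-invariant, there are $\sigma'\sim_{\delta+1}\sigma$ and a finite invariant set $E\subset Y$ such that $g\sigma'_x\sim_\delta\sigma'_{gx}$ for all $g\in\G$ and $x\in Y\setminus E$.
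\end{lem}
\begin{proof}
The group acts on the set of $\sim_\delta$-classes of germs $\eta_x\sim_{\delta+1}\sigma_x$, where $x$ ranges over $Y$. Let $A$ be the set of classes of the germs $\sigma_x$. The set $(\Delta(g\sigma,\sigma)\cap Y)^{(\delta)}$ is compact and discrete, so $gA\triangle A$ is finite. By property $\fw$ there is an invariant set $B$ with $A\triangle B$ finite.

Let $E$ be the set of points of $Y$ over which $B$ does not have exactly one element. It is finite and invariant. Apply Lemma~\ref{l-glue} at the finitely many points of $Y\setminus E$ over which $A$ and $B$ differ. This gives $\sigma'$ whose class at every point of $Y\setminus E$ lies in $B$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{t-main}]
Clearly (ii) implies (i). The converse is the case $\alpha=0$, $\beta=\omega_1$ of the following statement, which we prove by induction on $\beta$, for all $\alpha$ and $\sigma$ at once.
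\begin{quote}
\emph{Let $\sigma$ be $\beta$-invariant, and suppose that each periodic point $x\in Y$ carries an $\alpha$-invariant germ $\eta_x\sim_\beta\sigma_x$. Then there is an $\alpha$-invariant global structure $\tau\sim_\beta\sigma$.}
\end{quote}
If $\beta\le\alpha$, take $\tau=\sigma$. Otherwise let $\gamma\in[\alpha,\beta]$ be the least ordinal for which some $\tau\sim_\beta\sigma$ is $\gamma$-invariant, and suppose that $\gamma>\alpha$. Since $Y$ is compact and $\G$ is finitely generated, $\gamma$ is not a limit ordinal. So $\gamma=\delta+1$ with $\alpha\le\delta<\beta$. By Lemma~\ref{l-fw} we may assume that $g\tau_x\sim_\delta\tau_{gx}$ for all $g$ and all $x\in Y$ outside a finite invariant set $E$.

Transporting the given germ from one point of each orbit in $E$, we obtain germs $\eta_x\sim_\beta\tau_x$, $x\in E$, with $g\eta_x\sim_\alpha\eta_{gx}$ for all $g$. As $E$ is finite, there is $\beta'$ with $\delta\le\beta'<\beta$ and $\eta_x\sim_{\beta'+1}\tau_x$ for all $x\in E$. Lemma~\ref{l-glue} gives $\tau'$ with germs $\eta_x$ on $E$ and with $\tau'_x\sim_{\beta'}\tau_x$ on $Y\setminus E$.

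The structure $\tau'$ is $\beta'$-invariant: on $E$ because $\alpha\le\beta'$, and on $Y\setminus E$ because $\delta\le\beta'$. Moreover every periodic point $x\in Y$ carries a $\delta$-invariant germ that is $\sim_{\beta'}$-equivalent to $\tau'_x$, namely $\eta_x$ if $x\in E$ and $\tau_x$ otherwise. The inductive hypothesis for $\beta'$, with $\delta$ in place of $\alpha$, gives a $\delta$-invariant structure $\tau''\sim_{\beta'}\tau'\sim_\beta\sigma$. This contradicts the minimality of $\gamma$.
\end{proof}

\subsection{An action that cannot be smoothed outside a countable set}

\begin{proof}[Proof of Theorem~\ref{t-example}]
Let $\G$ be the preimage, in the universal cover of $\mathsf{Sp}(4,\R)$, of a torsion-free finite index subgroup of $\mathsf{Sp}(4,\Z)$. It is a Kazhdan group \cite[Section 1.7]{BHV}. It acts on the Siegel upper half space $\mathfrak H\cong\R^6$ with kernel a central subgroup $\langle z\rangle\cong\Z$, and $\G/\langle z\rangle$ acts freely and properly. The determinations of $\frac1{2\pi}\arg\det(CZ+D)$ give a smooth cocycle $c\colon\G\times\mathfrak H\to\R$ with $c(z,\cdot)=1$.

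Let $\Phi$ be the flow on $\R^2$ given in polar coordinates by $\dot\theta=1$, $\dot\varrho=f(\varrho)$, where $f$ is smooth, positive on $(1,2)$ and zero elsewhere. Define a smooth action on $\R^8=\mathfrak H\times\R^2$ by
\[
g\cdot(Z,y)=(gZ,\Phi_{c(g,Z)}y).
\]
Fix $p=(Z_0,y_0)$ with $1<|y_0|<2$. The points $p_n=z^n\cdot p$ accumulate on a whole circle as $n\to+\infty$, and on another as $n\to-\infty$. A small closed ball $B$ around $p$ has pairwise disjoint translates.

Choose a homeomorphism $\psi$ supported in the interior of $B$, which fixes $p$, is a $C^\infty$-diffeomorphism away from $p$, and is not $C^1$ at $p$. Put $A=\{g:c(g,Z_0)>0\}$. Let $h$ be the bijection of $\R^8$ equal to $g\psi g^{-1}$ on $g\cdot B$ for $g\in A$, and to the identity elsewhere. Set $\rho(s)=hsh^{-1}$ for $s\in\G$.

The map $\rho(s)$ agrees with $s$ except on the balls $g\cdot B$ for which exactly one of $g$, $sg$ lies in $A$. On such a ball it equals $sg\psi^{\pm1}g^{-1}$, and $|c(g,Z_0)|\le|c(s,gZ_0)|$. Only finitely many $g$ in each coset of $\langle z\rangle$ satisfy this inequality. By properness, these balls form a locally finite family. So $\rho(s)$ is a homeomorphism of $\R^8$ with a closed discrete singular set. We obtain an action $\G\to\Omega\Diff^\infty(\S^8)$ whose only finite orbit is $\{\infty\}$.

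Suppose that a countably singular $C^1$-diffeomorphism $\varphi$ smooths this action outside a countable closed invariant set $K$. We have $\rho(z)p_n=p_{n+1}$, and this orbit has uncountable closure, so it misses $K$. The map $\rho(z)$ is singular at $p_0$ and at no other $p_n$. Hence $\varphi$ is singular at $p_0$ or at $p_1$, and for $n\ne0$ it is singular at $p_n$ if and only if it is singular at $p_{n+1}$. So $\varphi$ is singular at all $p_n$ with $n\le0$, or at all $p_n$ with $n\ge1$. The union of $K$ with the singular set of $\varphi$ is closed and countable, yet it contains a circle. This is a contradiction.
\end{proof}

\section{Property $(T)$ and measure-preserving singular actions}\label{s-T}

\subsection{The tangent cocycle of a measure}

\begin{dfn}
Let $X\subset\R^d$ be a bounded Borel set. A Borel action of a countable group on $X$ is \emph{countably $C^1$} if, for each element $g$, the set $X$ is a countable union of Borel sets on each of which $g$ agrees with a $C^1$-diffeomorphism between open subsets of $\R^d$.
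\end{dfn}

No continuity is required. We may therefore cut a $d$-manifold into countably many Borel pieces contained in charts, and place scaled copies of them disjointly in a bounded subset of $\R^d$. In this way, an action on a manifold is countably $C^1$ on every invariant Borel set at whose points all elements are piecewise $C^1$.

The following is an elementary relative of the tangent bundles of measures used in geometric measure theory (cf.\ \cite{AM}).

\begin{lem}\label{l-tangent}
Let $\nu$ be a quasi-invariant probability measure for a countably $C^1$ action. After discarding an invariant null set, there are a Borel field of subspaces $T_x\subset\R^d$, with orthogonal projections $\pi_x$, and a Borel cocycle of linear isomorphisms $D(g,x)\colon T_x\to T_{gx}$, with the following properties.
\begin{enumerate}[(i)]
\item If $g$ agrees with a $C^1$-diffeomorphism $h$ on a Borel set, then $D(g,x)=dh(x)|_{T_x}$ almost everywhere on this set.
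\item For each $g$ there is a countable Borel partition of $X$ such that on each piece, uniformly as $|y-x|\to0$,
\begin{equation}\label{e-taylor}
y-x=\pi_x(y-x)+o(|y-x|),\qquad gy-gx=D(g,x)\pi_x(y-x)+o(|y-x|).
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
For $k=0,\dots,d$ in turn, choose a set $X_k$ of maximal measure among the Borel sets that are disjoint from the previous ones and covered by countably many $k$-dimensional $C^1$-submanifolds. These sets partition $X$ and are invariant, up to null sets. The measure $\nu|_{X_k}$ vanishes on submanifolds of dimension less than $k$.

Let $V$ be a $k$-dimensional submanifold and $F$ a $C^1$ function. The set of $x\in V$ with $F(x)=0$ and $dF(x)|_{T_xV}\ne0$ is a submanifold of dimension $k-1$. Hence $dF(x)$ vanishes on $T_xV$ at almost every point of $X_k\cap V\cap\{F=0\}$.

Applying this to local equations of a second submanifold shows that $T_x:=T_xV$, for $x\in X_k\cap V$, is well defined almost everywhere. Applying it to the coordinates of the difference of two extensions of $g$ shows that (i) defines $D(g,x)$ unambiguously. As $h(V)$ is again a submanifold, quasi-invariance gives $D(g,x)T_x=T_{gx}$ almost everywhere, and the chain rule gives the cocycle identity. For (ii), take pieces on which $g=h$ and which lie in compact subsets of the intersection of $V$ with the domain of $h$.
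\end{proof}

\subsection{Compact Lie models}

\begin{thm}\label{t-lie}
Consider a countably $C^1$ action of a countable Kazhdan group $\G$ on $X\subset\R^d$, preserving an ergodic probability measure $\mu$. Assume that the cocycle $D$ of $\mu$ preserves a measurable field of inner products on the spaces $T_x$. Then the action is measurably isomorphic to the action on a homogeneous space $K/C$, where $K$ is a compact Lie group in which $\G$ has dense image, and $\dim K/C\le d$.
\end{thm}

We use property $(T)$ in the following form. There are a finite set $S\subset\G$ and $\kappa>0$ such that, in every unitary representation, a vector $\xi$ is within $\kappa^{-1}\max_{s\in S}\|s\xi-\xi\|$ of its projection to the invariant vectors.

\begin{proof}
Extend the invariant norms to $\R^d$ by $\|v\|_x^2=\|\pi_xv\|_x^2+|v-\pi_xv|^2$. Given $g\in\G$, there are compact sets $L\subset X$, of measure arbitrarily close to $1$, with the following properties. The map $g|_L$ is a homeomorphism onto its image. For $x\in L\cup gL$ the norm $\|\cdot\|_x$ is within a fixed factor $\Lambda\geq 1$ of the Euclidean norm. Finally \eqref{e-taylor} holds uniformly on $L$. Indeed, we can take for $L$ a finite union of compact subsets of the pieces. It follows that
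\begin{equation}\label{e-iso}
\|gy-gx\|_{gx}=(1+o(1))\|y-x\|_x\qquad(x,y\in L,\ |y-x|\to0).
\end{equation}

The first step extends Zimmer's theorem \cite{Z91} to arbitrary measures.

\begin{claim}
The $\G$-orbits in $L^2(\mu)$ are relatively compact.
\end{claim}
\begin{proof}[Proof of claim]
For $t>0$ put
\[
q_t(x,y)=\bigl(1-\|y-x\|_x/t\bigr)_+,\qquad Z_t(x)=\int q_t(x,y)\,d\mu(y),\qquad p_t(x,y)=q_t(x,y)/Z_t(x).
\]
Fix $g$ and $L$. By Besicovitch's density theorem, almost every $x\in L$ is a $\mu$-density point of $L$ such that $gx$ is a $\mu$-density point of $gL$. For such $x$, as $t\to0$,
\begin{equation}\label{e-kernel}
\int|q_t(gx,gy)-q_t(x,y)|\,d\mu(y)=o\bigl(\mu(B(x,\Lambda t))+\mu(B(gx,\Lambda t))\bigr).
\end{equation}
Indeed, the integrand vanishes unless $y\in B(x,\Lambda t)$ or $gy\in B(gx,\Lambda t)$. It is uniformly $o(1)$ for $y\in L$ by \eqref{e-iso}, and the points $y\notin L$ are handled by density and invariance of $\mu$.

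For $x\in L\cup gL$ we have $Z_t(x)\ge\frac12\mu(B(x,t/2\Lambda))$. Partitioning $\R^d$ into cubes $Q$ of diameter less than $t/2\Lambda$ and of side comparable to it gives
\[
\int\frac{\mu(B(x,\Lambda t))}{\mu(B(x,t/2\Lambda))}\,d\mu(x)\le\sum_Q\mu\bigl(\{y:\operatorname{dist}(y,Q)\le\Lambda t\}\bigr)\le C(d,\Lambda)
\]
for every $t$. So the left side of \eqref{e-kernel}, divided by $\max\{Z_t(x),Z_t(gx)\}$, tends to $0$ in probability on $L$, hence on $X$. The quantity $\int|p_t(gx,gy)-p_t(x,y)|\,d\mu(y)$ is at most twice this ratio, and at most $2$. Therefore $\|gp_t-p_t\|_{L^1(\mu\times\mu)}\to0$.

The unit vectors $\sqrt{p_t}\in L^2(\mu\times\mu)$ are thus almost invariant. By property $(T)$ they approach invariant vectors, so
\[
\varepsilon_t:=\sup_{g\in\G}\|gp_t-p_t\|_{L^1(\mu\times\mu)}\longrightarrow0.
\]
Let $F$ be continuous on $\R^d$ with $|F|\le1$, and let $P_t$ be the operator with kernel $p_t$. For every $g$,
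\[
\|P_t(F\circ g)-F\circ g\|_1\le2\varepsilon_t+\iint|F(y)-F(x)|\,p_t(x,y)\,d\mu\,d\mu,
\]
and the right side tends to $0$. An operator with integrable kernel maps the unit ball of $L^\infty$ to a relatively compact subset of $L^1$. So the orbit of $F$ is totally bounded in $L^1$, and hence in $L^2$. Multiples of such functions are dense in $L^2$.
\end{proof}

By Mackey's theorem \cite{Mac}, $(X,\mu)$ is isomorphic to $K/C$, where $K$ is a compact metrisable group in which $\G$ has dense image, and the closed subgroup $C$ contains no non-trivial normal subgroup of $K$. If $C$ is open we are done, so we assume it is not. Let $f\colon K\to X$ be the resulting measurable map, so that $f(gk)=gf(k)$ for $g\in\G$. For $u\in K$ define
\[
v_u(k)=f(ku)-f(k)\in\R^d .
\]
Then $v_u=0$ if $u\in C$, and $v_u\ne0$ almost everywhere otherwise. The map $u\mapsto v_u$ is continuous for convergence in probability with respect to Haar measure.

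The group $\G$ acts unitarily, through $D$, on the square-integrable sections $k\mapsto w(k)\in T_{f(k)}$. Let $W$ be the space of invariant sections. Since $\G$ is ergodic on $K$, pointwise inner products of elements of $W$ are constant. Hence $\dim W\le d$, and $\|w(k)\|_{f(k)}=\|w\|$ almost everywhere for $w\in W$.

For $u\notin C$, let $m_u>0$ be a median of $k\mapsto\|v_u(k)\|_{f(k)}$. These medians are bounded, because $X$ is bounded. Let
\[
e_u(k)=\pi_{f(k)}v_u(k)\,/\,\|v_u(k)\|_{f(k)},
\]
and let $\bar e_u$ be the projection of this section to $W$. It depends continuously on $u\in K\setminus C$. Put $w(u)=m_u\bar e_u$ for $u\notin C$, and $w(u)=0$ for $u\in C$.

\begin{claim}\label{c-approx}
As $u\to1$ outside $C$, we have $\|\bar e_u\|\to1$, and $(v_u-w(u))/m_u\to0$ in probability.
\end{claim}
\begin{proof}[Proof of claim]
Fix $s\in S$ and a set $L$ for $s$. The points $f(k)$ and $f(ku)$ both lie in $L$ with probability at least $2\mu(L)-1$, and their distance tends to $0$ in probability. Moreover $v_u(sk)=sf(ku)-sf(k)$.

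Put $\phi_u(k)=\log(\|v_u(k)\|_{f(k)}/m_u)$. By \eqref{e-iso}, $\phi_u(sk)-\phi_u(k)\to0$ in probability. So $\arctan\phi_u$ is almost invariant in $L^2(K)$, and by property $(T)$ its distance to the constants tends to $0$. Since $0$ is a median, $\phi_u\to0$ in probability.

By \eqref{e-taylor} and \eqref{e-iso}, it follows that $v_u/m_u-e_u\to0$ and $e_u(sk)-D(s,f(k))e_u(k)\to0$ in probability. The sections $e_u$ have pointwise norm at most $1$, tending to $1$ in probability. They are therefore almost invariant vectors with $\|e_u\|\to1$, and property $(T)$ gives $\|e_u-\bar e_u\|\to0$.
\end{proof}

\begin{claim}\label{c-add}
As $u,u'\to1$, we have $\|w(uu')-w(u)-w(u')\|=o(\|w(u)\|+\|w(u')\|)$.
\end{claim}
\begin{proof}[Proof of claim]
We have $v_{uu'}(k)=v_u(k)+v_{u'}(ku)$. View elements of $W$ as $\R^d$-valued functions on $K$. As $u\to1$, the difference $w(ku)-w(k)$ tends to $0$ in probability, uniformly over the unit sphere of the finite-dimensional space $W$. Right translations preserve Haar measure. So by Claim~\ref{c-approx}, the section $w(uu')-w(u)-w(u')$ is
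\[
o\bigl(\|w(u)\|+\|w(u')\|+\|w(uu')\|\bigr)
\]
in probability. It lies in $W$, so its pointwise norm is constant and the same bound holds for its norm. The term $\|w(uu')\|$ can then be absorbed by the triangle inequality.
\end{proof}

Choose a neighbourhood $V$ of $1$ on which $w$ vanishes only at points of $C$, and on which $\|w(u^2)\|\ge\frac32\|w(u)\|$. Since $w$ is bounded, every subgroup contained in $V$ lies in $C$. By the Peter--Weyl theorem, $V$ contains a closed normal subgroup with Lie quotient. This subgroup must be trivial, so $K$ is a Lie group.

Finally, let $\mathfrak m$ be a complement to the Lie algebra of $C$, and let $\xi$ range over a small sphere in $\mathfrak m$, so that $\exp\xi\notin C$. Claim~\ref{c-add} with $u'=u^{-1}$ shows that $\bar e_{\exp\xi}\ne\bar e_{\exp(-\xi)}$. The continuous map $\xi\mapsto\bar e_{\exp\xi}\in W$ thus separates antipodal points. The Borsuk--Ulam theorem gives $\dim K/C=\dim\mathfrak m\le\dim W\le d$.
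\end{proof}

\subsection{Finite orbits}

The Zimmer range is stable under passing to finite index subgroups. We use it only through property $(T)$ and the following known facts.

\begin{lem}\label{l-range}
Let $(\G,d)$ be in the Zimmer range.
\begin{enumerate}[(i)]
\item Every measurable cocycle with values in $\mathsf{GL}(k,\R)$, $k\le d$, over an ergodic probability-preserving action of $\G$ is cohomologous to a cocycle with values in $\mathsf O(k)$.
\item If $\G$ has dense image in a compact Lie group $K$, then every homogeneous space of $K$ of dimension at most $d$ is finite.
\end{enumerate}
\end{lem}
\begin{proof}
In case (a), part (i) holds because $\mathsf{GL}(2,\R)$ has the Haagerup property \cite{Z84,Jol}. In case (b) it is Zimmer's consequence of cocycle superrigidity and property $(T)$, which requires no integrability; see \cite[Theorems 5.2.5 and 9.1.1, and Section 9.4]{Zbook}.

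For (ii), the identity component of $K$ is semisimple by property $(T)$. If the homogeneous space is infinite, some simple factor has an orbit of positive dimension at most $d$. In case (a) this factor is locally isomorphic to $\mathsf{SO}(3)$, so a finite index subgroup of $\G$ has dense image in $\mathsf{SO}(3)$. But countable Kazhdan subgroups of $\mathsf{SO}(3)$ are finite \cite{Z84}. In case (b), Margulis's superrigidity and arithmeticity theorems show that the factor is a compact form of a simple factor of $\mathfrak g_{\mathbb C}$ (see \cite{BFH}). This contradicts $d<d_G$.
\end{proof}

Together with Theorem~\ref{t-lie} this gives:

\begin{cor}\label{c-finite}
If $(\G,d)$ is in the Zimmer range, every ergodic invariant probability measure of a countably $C^1$ action on a subset of $\R^d$ is carried by a finite orbit.
\end{cor}

\section{Piecewise differentiable actions}\label{s-piecewise}

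In this section a point is \emph{singular} for a homeomorphism if the latter is not piecewise $C^1$ near it.

\subsection{A stability theorem}

We recall some elementary facts on continuous selections (see \cite{Sch}). Let $g$ be a homeomorphism fixing $0\in\R^d$, and a selection of diffeomorphisms $g_1,\dots,g_m$ near $0$. We may discard those with $g_i(0)\ne0$. Then $g^{-1}$ is a selection of the $g_i^{-1}$, and it follows that piecewise $C^1$ germs form a groupoid. The Dini derivatives of $g$ along segments are bounded by those of the $g_i$, so $g$ is locally bi-Lipschitz.

The function $t\mapsto g(tv)/t$ is continuous, and as $t\downarrow0$ it accumulates only on the finite set $\{dg_i(0)v\}$. So it has a limit $g'(v)$. The \emph{tangent map} $g'$ is a homeomorphism of $\R^d$ and a selection of the linear maps $dg_i(0)$. We have $g(x)=g'(x)+o(|x|)$ and $(gh)'=g'h'$.

Call a homeomorphism of $\R^d$ \emph{finitely PL} if it is a selection of finitely many affine maps. It is then affine on each chamber of a finite hyperplane arrangement: take hyperplanes containing the coincidence sets of these maps, and use connectedness of the chambers. The first part of the next lemma is an argument of Calegari and Rolfsen \cite{CR}; see also \cite{Ye}.

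\begin{lem}\label{l-PL}
Let $\Lambda$ be a finitely generated group with $\operatorname{Hom}(\Lambda,\R)=0$, acting on $\R^d$ by finitely PL homeomorphisms. If the action is trivial on a non-empty open set, or if every element has bounded displacement, then the action is trivial.
\end{lem}
\begin{proof}
Take an arrangement adapted to a finite symmetric generating set. In the first case the action is trivial on some chamber. Near a generic point of a wall of this chamber, in suitable coordinates, each generator is the identity for $t\le0$ and has the form $(y,t)\mapsto(y+tb,ct)$, $c>0$, for $t\ge0$. This defines a homomorphism $\Lambda\to\R^{d-1}\rtimes\R_{>0}$, which must be trivial. So the action is trivial on the adjacent chambers, and by induction on all of them.

In the second case, choose a chamber containing arbitrarily large balls. On it each generator is a translation. At the centre of a large enough ball, a given word acts by the sum of the corresponding vectors. These vectors therefore define a homomorphism $\Lambda\to\R^d$. It is zero, and the first case applies.
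\end{proof}

We can now extend Thurston's stability theorem \cite{Th}, whose PL version is due to Ye \cite{Ye}.

\begin{prop}\label{p-stab}
Let $\Lambda$ be a finitely generated group with $\operatorname{Hom}(\Lambda,\R)=0$, acting on a connected piecewise $C^1$ manifold $M$ of dimension $d$. Assume that all singular sets have dimension at most $d-2$ (are empty if $d=1$). Suppose that $\Lambda$ fixes a point $p$ which is singular for no element, and that the tangent maps at $p$ are the identity on a common non-empty open set. Then the action is trivial.
\end{prop}
\begin{proof}
Let $S$ be a finite symmetric generating set. We first show that the action is trivial near $p$, which we take to be $0\in\R^d$. By Lemma~\ref{l-PL} all tangent maps are the identity, so $\delta(x):=\max_{s\in S}|sx-x|=o(|x|)$.

Suppose that $\delta$ does not vanish near $0$. Choose $y_n\to0$ such that $\delta(y_n)>0$ and $\delta\le|y_n|/2n$ on $\overline B(0,2|y_n|)$. Let $x_n$ maximise $\delta(x)-|x-y_n|/n$ on $\overline B(y_n,|y_n|)$, and put $t_n=\delta(x_n)$. The maximum is positive, so $t_n>0$ and $|x_n-y_n|\le nt_n\le|y_n|/2$. By maximality,
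\begin{equation}\label{e-pick}
\delta(x_n+t_nv)\le t_n(1+|v|/n)\qquad\text{for }|v|\le n.
\end{equation}
For each $g\in\Lambda$, the maps $v\mapsto(g(x_n+t_nv)-x_n)/t_n$ are uniformly bi-Lipschitz on larger and larger balls, and bounded at $v=0$. Along a subsequence they converge for all $g$, and the limits form an action of $\Lambda$ on $\R^d$.

If $g$ is a selection of $g_1,\dots,g_m$, the corresponding rescaling of $g_i$ is $c_{i,n}+dg_i(0)v+o(1)$, locally uniformly in $v$. We may assume that each sequence $(c_{i,n})_n$ converges or tends to infinity. So the limit action is finitely PL. By \eqref{e-pick} the generators have displacement at most $1$, and one of them moves the origin by exactly $1$. This contradicts Lemma~\ref{l-PL}.

Now let $O$ be the interior of the fixed set of $\Lambda$, and let $U$ be the complement of the singular sets of the generators. The set $U$ is open, dense and connected \cite[Chapter IV]{HW}, and it meets $O$. If $U\not\subset O$, then in some chart there is an open ball in $O$ whose boundary contains a point $q\in U\setminus O$. The point $q$ is fixed and is singular for no element, and the tangent maps at $q$ are the identity on a half-space. The first part gives $q\in O$, a contradiction. So $U\subset O$, and the action is trivial.
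\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-volume}]
The points at which all elements are piecewise $C^1$ and differentiable form an invariant Borel set of full measure. Applying Corollary~\ref{c-finite} to an ergodic component of $\mu$, we find a periodic point $p$ in this set.

Consider the derivative representation of $\G_p$ at $p$. By Lemma~\ref{l-range}(i), applied to the action on a point, its image has compact closure. By Lemma~\ref{l-range}(ii) this closure has finite orbits in $\R^d$, so it is finite. The kernel has finite index in $\G$, hence has property $(T)$. By Proposition~\ref{p-stab} it acts trivially.
\end{proof}

\subsection{Existence of invariant measures}

\begin{prop}\label{p-measure}
Let a lattice $\G\subset G$ act by homeomorphisms on a piecewise $C^1$ manifold of dimension $d<\rk G$. Every non-empty compact invariant set $Y$ without singular points carries an invariant probability measure.
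\end{prop}

For diffeomorphisms this follows from \cite{BRHW,BDZ}. As in \cite{BDZ}, where the idea is attributed to Hurtado, we use an element on which all Lyapunov functionals vanish. We then need an invariance principle in the spirit of Ledrappier \cite{Led} and Avila--Viana \cite{AV}. We prove it in a form that is insensitive to the singularities.

\setcounter{claim}{0}
\begin{proof}
Write $|\gamma|$ for word length in $\G$. Cut $Y$ into finitely many Borel pieces that are relatively compact in charts, and so identify it with a bounded set $X\subset\R^d$. By compactness, each generator is given on finitely many Borel pieces of $X$ by bi-Lipschitz $C^1$-diffeomorphisms. Hence there is $C_0$ such that each $\gamma$ is $e^{C_0|\gamma|}$-bi-Lipschitz on each of at most $e^{C_0|\gamma|}$ Borel pieces covering $X$.

Let $Z=(G\times Y)/\G$ be the suspension, on which $G$ acts continuously. A Borel fundamental domain identifies $Z$ with $G/\G\times X$, and the action with $g(b,x)=(gb,\beta(g,b)x)$. The domain can be chosen so that, for each compact set $Q\subset G$,
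\begin{equation}\label{e-int}
b\mapsto\sup_{g\in Q}|\beta(g,b)|\quad\text{lies in }L^p(G/\G)\text{ for all }p<\infty .
\end{equation}
This is clear for cocompact lattices, and in general it is a standard consequence of \cite{LMR} (see \cite{BDZ,BFH2}).

Let $A\subset G$ be a maximal connected split torus. Probability measures on $Z$ projecting to Haar measure form a compact convex set, so one of them, $\mu$, is $A$-invariant. Since $A$ is ergodic on $G/\G$, we may take $\mu$ ergodic. We will show that $\mu$ is $G$-invariant, which gives a $\G$-invariant probability measure on $Y$.

Let $\nu$ be a convex combination, with positive coefficients, of all $\G$-translates of the marginal of $\mu$ on $X$. Apply Lemma~\ref{l-tangent} to $\nu$, and replace $X$ by the resulting invariant conull set. We may assume that $\log^+\|D(\gamma,x)^{\pm1}\|\le C_1|\gamma|$ everywhere. The set $G/\G\times X$ is $G$-invariant and $\mu$-conull, and on it we have the linear cocycle
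\[
\mathcal D(g,(b,x))=D(\beta(g,b),x).
\]
By the Oseledets theorem for $A$, its exponents are given by at most $d$ linear functionals on the Lie algebra of $A$. As $d<\dim A$, they all vanish at some $a\ne1$. Thus
\begin{equation}\label{e-zero}
\int\log^+\|\mathcal D(a^n,z)^{-1}\|\,d\mu(z)=o(|n|).
\end{equation}

Let $\cP_j$ be the partition of $X$ into dyadic cubes of side $2^{-j}$.

\begin{claim}\label{c-entropy}
There is $C$ such that, for every $\gamma\in\G$ and every probability measure $m$ on $X$, we have $H_m(\cP_j\mid\gamma^{-1}\cP_j)\le C(1+|\gamma|)$ for all $j$, and
\[
\limsup_{j\to\infty}H_m(\cP_j\mid\gamma^{-1}\cP_j)\le C+d\int\log^+\|D(\gamma,x)^{-1}\|\,dm(x).
\]
\end{claim}
\begin{proof}[Proof of claim]
Suppose that $|y-x|\le\lambda|\gamma y-\gamma x|$ on a set $Q$, with $\lambda\ge1$. Then the intersection of $Q$ with an atom of $\gamma^{-1}\cP_j$ meets at most $c_d\lambda^d$ atoms of $\cP_j$. Applied to the bi-Lipschitz pieces of $\gamma$, this gives the first bound.

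By \eqref{e-taylor}, $X$ has a countable Borel partition $(Q_i)$ such that the inequality holds on $Q_i$ with a constant $\lambda_i\geq 1$ satisfying $\lambda_i\le4\max\{1,\|D(\gamma,x)^{-1}\|\}$ for all $x\in Q_i$. Let $\mathcal Q=\{Q_1,\dots,Q_N,R\}$, where $R$ is the union of the remaining pieces. Then
\[
H_m(\cP_j\mid\gamma^{-1}\cP_j)\le H_m(\mathcal Q\mid\gamma^{-1}\cP_j)+\sum_{i\le N}m(Q_i)\log(c_d\lambda_i^d)+m(R)\,C(1+|\gamma|).
\]
The partitions $\gamma^{-1}\cP_j$ increase to the Borel $\sigma$-algebra, so the first term tends to $0$ as $j\to\infty$. Now let $N\to\infty$.
\end{proof}

\begin{claim}
The measure $\mu$ is invariant under $U=\{u\in G:a^nua^{-n}\to1\text{ as }n\to+\infty\}$.
\end{claim}
\begin{proof}[Proof of claim]
Let $\theta$ be a probability measure on $U$ whose support is a compact neighbourhood of $1$. Let $u_1,u_2,\dots$ be independent with law $\theta$. The infinite product $u_1(au_2a^{-1})(a^2u_3a^{-2})\cdots$ converges, and its law $\phi$ has compact support. Put $\omega_i=u_ia$. Since $\mu$ is $a$-invariant, the measure $\bar\mu=\phi*\mu$ is stationary for the law of $\omega_1$.

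Let $z\sim\mu$ and $u_0\sim\phi$ be independent of each other and of the $\omega_i$. Put $z_0=u_0z$ and $z_n=(b_n,x_n)=\omega_nz_{n-1}$, so that each $z_n$ has law $\bar\mu$. Write $\omega=(\omega_1,\dots,\omega_n)$, and let $I$ denote mutual information. Given $\omega_{i+1},\dots,\omega_n$, the variables $z_n$ and $z_i$ determine each other. So the chain rule gives
\[
I(\omega;z_n)=\sum_{i=1}^nI(\omega_i;z_n\mid\omega_{i+1},\dots,\omega_n)=\sum_{i=1}^nI(\omega_i;z_i)=n\,I(\omega_1;z_1).
\]
Haar measure is invariant, so $b_n$ is independent of $\omega$, and $I(\omega;z_n)=\lim_jI(\omega;\cP_j(x_n)\mid b_n)$. By stationarity and independence, $H(\cP_j(x_n)\mid b_n)=H(\cP_j(x_0)\mid b_0,\omega)$. Moreover $(b_n,\omega)$ and $(b_0,\omega)$ determine each other. Therefore
\[
I(\omega;\cP_j(x_n)\mid b_n)=H(\cP_j(x_0)\mid b_0,\omega)-H(\cP_j(x_n)\mid b_0,\omega)\le H(\cP_j(x_0)\mid\cP_j(x_n),b_0,\omega).
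\]
Given $(b_0,\omega)$ we have $x_n=\gamma x_0$ for the fixed element $\gamma=\beta(\omega_n\cdots\omega_1,b_0)$, whose length is integrable by \eqref{e-int}. Claim~\ref{c-entropy} and Fatou's lemma give
\[
n\,I(\omega_1;z_1)\le C+d\,\mathbb E\log^+\|\mathcal D(\omega_n\cdots\omega_1,z_0)^{-1}\|.
\]
Write $\omega_n\cdots\omega_1u_0=u'a^n$, where $u'$ has law $\phi$. Then
\[
\mathcal D(\omega_n\cdots\omega_1,z_0)=\mathcal D(u',a^nz)\,\mathcal D(a^n,z)\,\mathcal D(u_0,z)^{-1}.
\]
By \eqref{e-int} the outer factors contribute $O(1)$ to the expectation, and by \eqref{e-zero} the middle one contributes $o(n)$. Hence $I(\omega_1;z_1)=0$.

This means that $ua\,\bar\mu=\bar\mu$ for $\theta$-almost every $u$, and by continuity for every $u$ in the support of $\theta$. So $\bar\mu$ is invariant under $a$ and $U$. Finally $\bar\mu=a^n\bar\mu=(a^n\phi a^{-n})*\mu\to\mu$, so $\mu=\bar\mu$.
\end{proof}

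The same argument applies to $a^{-1}$. As $\mathfrak g$ is simple, the subgroups contracted by $a$ and by $a^{-1}$ generate $G$. So $\mu$ is $G$-invariant.
\end{proof}

\subsection{Finite image}

\begin{prop}\label{p-image}
Let a lattice $\G\subset G$ act on a connected piecewise $C^1$ manifold of dimension $d<\rk G$, with all singular sets of dimension at most $d-2$. If some non-empty compact invariant set $Y$ contains no singular point, then the action has finite image.
\end{prop}
\begin{proof}
We have $\rk G<n_G$. We also have $\rk G\le d_G$, since a torus acting almost effectively on a connected manifold has dimension at most that of the manifold. So $(\G,d)$ is in the Zimmer range. By Proposition~\ref{p-measure} and Corollary~\ref{c-finite}, $Y$ contains a periodic point $p$.

We argue by induction on $d$, for all lattices in $G$. The tangent maps at $p$ give an action of the lattice $\G_p$ on the sphere of directions $\S^{d-1}$. Each element is a continuous selection of projective diffeomorphisms, so it is piecewise $C^1$. This action has finite image, trivially if $d=1$ and by induction otherwise.

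Let $\Lambda$ be its kernel. For each $v\ne0$ and $g\in\Lambda$ we have $g'(v)=\chi_v(g)v$, where $\chi_v\colon\Lambda\to\R_{>0}$ is a homomorphism. It is trivial by property $(T)$. By Proposition~\ref{p-stab}, the finite index subgroup $\Lambda$ acts trivially.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-piecewise}]
For (i), apply Proposition~\ref{p-image} to the closure of the orbit. For (ii), suppose that a non-empty compact invariant set $Y$ contains no periodic point of the stated kind. Apply Theorem~\ref{t-main} with $\cG$ the groupoid of piecewise $C^1$ germs. We obtain a conjugate action with no singular point in the image of $Y$. Its singular sets are still countable, so they have dimension at most $0\le d-2$. By Proposition~\ref{p-image} the image is finite, contrary to the assumption.
\end{proof}

\section{Singular actions on the sphere}\label{s-sphere}

On $\S^2$, a topological argument can replace Proposition~\ref{p-stab}.

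\begin{proof}[Proof of Theorem~\ref{t-sphere}]
We may assume that the group $\G$ preserves orientation. An almost everywhere differentiable map agrees with a $C^1$ map outside a set of arbitrarily small measure \cite[3.1.16]{Fed}. The critical values of a $C^1$ map between surfaces form a null set. Since our maps preserve area, the critical points can be discarded. So the action is countably $C^1$ on an invariant conull set. By Corollary~\ref{c-finite}, applied to the ergodic components, almost every point is periodic. In particular periodic points are dense.

Let $F$ be a finite invariant set with at least three points. The pure mapping class group of $(\S^2,F)$ is an iterated extension of free groups, so it has no non-trivial Kazhdan subgroup. Hence $\G$ has finite image in the mapping class group of $(\S^2,F)$. By Nielsen realisation this image is isomorphic to a subgroup of $\mathsf{SO}(3)$ (see \cite{FM} for both facts). It therefore has an abelian subgroup of index at most $60$.

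Let $\G_1$ be the intersection of the finitely many subgroups of $\G$ of index at most $60$. Then $[\G_1,\G_1]$ fixes every such set $F$ pointwise, so it is trivial by density. On the other hand it has finite index in $\G$, by property $(T)$.
\end{proof}

\begin{thebibliography}{99}\footnotesize
\bibitem{AM} G. Alberti, A. Marchese, \emph{On the differentiability of Lipschitz functions with respect to measures in the Euclidean space}, Geom. Funct. Anal. 26 (2016).
\bibitem{ABZ} J. An, A. Brown, Z. Zhang, \emph{Zimmer's conjecture for non-split semisimple Lie groups}, arXiv:2411.13858.
\bibitem{AV} A. Avila, M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).
\bibitem{BHV} B. Bekka, P. de la Harpe, A. Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.
\bibitem{BDZ} A. Brown, D. Damjanovi\'c, Z. Zhang, \emph{$C^1$ actions on manifolds by lattices in Lie groups}, Compos. Math. 158 (2022).
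\bibitem{BFH} A. Brown, D. Fisher, S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022).
\bibitem{BFH2} A. Brown, D. Fisher, S. Hurtado, \emph{Zimmer's conjecture for non-uniform lattices: escape of mass and growth of cocycles}, Geom. Funct. Anal. (2026).
\bibitem{BRHW} A. Brown, F. Rodriguez Hertz, Z. Wang, \emph{Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, Ann. of Math. 196 (2022).
\bibitem{CR} D. Calegari, D. Rolfsen, \emph{Groups of PL homeomorphisms of cubes}, arXiv:1401.0570.
\bibitem{Cor} Y. Cornulier, \emph{Commensurating actions for groups of piecewise continuous transformations}, arXiv:1803.08572.
\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.
\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
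\bibitem{HW} W. Hurewicz, H. Wallman, \emph{Dimension theory}, Princeton Univ. Press, 1941.
\bibitem{Jol} P. Jolissaint, \emph{Borel cocycles, approximation properties and relative property T}, Ergodic Theory Dynam. Systems 20 (2000).
\bibitem{Led} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lecture Notes in Math. 1186, Springer, 1986.
\bibitem{LM} H. Lee, N. Miller, \emph{Groups with Property (T) and the Zimmer program}, arXiv:2612.17293.
\bibitem{LMT} Y. Lodha, N. Matte Bon, M. Triestino, \emph{Property FW, differentiable structures, and smoothability of singular actions}, arXiv:1803.08567.
\bibitem{LMR} A. Lubotzky, S. Mozes, M. S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES 91 (2000).
\bibitem{Mac} G. W. Mackey, \emph{Ergodic transformation groups with a pure point spectrum}, Illinois J. Math. 8 (1964).
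\bibitem{Sch} S. Scholtes, \emph{Introduction to piecewise differentiable equations}, Springer, 2012.
\bibitem{Th} W. P. Thurston, \emph{A generalization of the Reeb stability theorem}, Topology 13 (1974).
\bibitem{Ye} S. Ye, \emph{Piecewise linear actions and Zimmer's program}, arXiv:1301.6366.
\bibitem{Z84} R. J. Zimmer, \emph{Kazhdan groups acting on compact manifolds}, Invent. Math. 75 (1984).
\bibitem{Zbook} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.
\bibitem{Z91} R. J. Zimmer, \emph{Spectrum, entropy, and geometric structures for smooth actions of Kazhdan groups}, Israel J. Math. 75 (1991).
\end{thebibliography}
\end{document}
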